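\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newcommand{\df}{\operatorname{def}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\one}{\mathbf 1}
\newcommand{\qed}{\hfill$\Box$\medskip}

\title{Colouring dense graphs from random lists}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a graph on $n$ vertices, each of which receives an independent uniformly random list of $k$ colours out of $s=s(n)$. For every fixed $k\ge2$ and every $G$ we determine, up to an error of $o(n)$, the value of $s$ at which $G$ becomes colourable from the lists. In particular, every dense graph has a sharp threshold. Its location is given by a variational formula involving vertex covers of small random samples of $G$. For $k=2$ it is twice the largest eigenvalue of $G$. For $K_{n,n}$, the graph studied by Krivelevich and Nachmias, it is $2n/\alpha_k$, where $\alpha_k$ is the random $k$-SAT threshold.
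\end{abstract}

\section{Introduction}

Suppose that every vertex $v$ of a simple graph $G$ has a list $L(v)$ of colours. We call $G$ {\em colourable} from the lists if it has a proper colouring in which each $v$ gets a colour of $L(v)$. This notion goes back to Vizing \cite{Viz} and to Erd\H{o}s, Rubin and Taylor \cite{ERT}. In this paper the lists are independent uniformly random $k$-subsets of $[s]=\{1,\ldots,s\}$, with $k$ fixed, and we ask for which $s$ a colouring is likely to exist.

Krivelevich and Nachmias \cite{KN} showed that for $K_{n,n}$ this property has a sharp threshold. They located it at $s=2n$ for $k=2$, and for larger $k$ between
$$\frac{n}{2^{k-1}\ln2}\qquad\text{and}\qquad\frac{n}{2^{k-1}\ln2-(k+1)\ln2-1},$$
the second bound being meaningful for $k\ge4$. Casselgren \cite{Cas} extended the case $k=2$ to balanced complete multipartite graphs. For the complete graph one needs a system of distinct representatives, and the threshold is that of cuckoo hashing \cite{FP,FM}. For general graphs, Hefetz and Krivelevich \cite{HK} gave a sufficient condition in terms of the order and the maximum degree.

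The problem for $K_{n,n}$ is random $k$-SAT with monotone clauses. Larsson Danielsson and Markstr\"om \cite{LM} gave a one-sided comparison with ordinary random $k$-SAT and conjectured that the two thresholds coincide. That ordinary random $k$-SAT has a limiting threshold density $\alpha_k$ was proved by Ding, Sly and Sun \cite{DSS} for large $k$ and by Carenini \cite{Car} for all $k\ge3$. Panchenko \cite{Pan3} expressed $\alpha_k$ by a variational formula, and Achlioptas and Vorobyev \cite{AV} evaluated it; for example, $\alpha_3=4.26678\ldots$

Here we find the threshold for all dense graphs. In Section 2 we define, by a variational formula, a graph parameter $c_k(G)$, which does not change under balanced blow-ups of $G$. Let $G=G_n$ be an arbitrary graph on $n$ vertices, and let $p(n)$ be the probability that it is colourable from the random lists.

\begin{theo}\label{main}
For every fixed $k\ge2$ and $\epsilon>0$, and every $s=s(n)\to\infty$,
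$$p(n)=\begin{cases}o(1),& s\le(c_k(G_n)-\epsilon)n,\\ 1-o(1),& s\ge(c_k(G_n)+\epsilon)n.\end{cases}$$
\end{theo}

Some lower bound on $s$ is needed, since $K_{n,n}$ is colourable from any lists when $s\le2k-2$. In the next theorem $\lambda_1$ is the largest adjacency eigenvalue and $\chi_f$ is the fractional chromatic number.

\begin{theo}\label{values}
Let $G$ have $n$ vertices and $\rho n^2/2>0$ edges.
\begin{enumerate}
\item[(a)] $(\rho/2)^{k-1}\le c_k(G)\le k^2$.
\item[(b)] $c_2(G)=2\lambda_1(G)/n$.
\item[(c)] If $G$ is a balanced complete bipartite graph and $k\ge3$, then $c_k(G)=1/\alpha_k$.
\item[(d)] If $k\ge4$ and $q=1-1/\chi_f(G)$, then $q^k/n^2\le c_k(G)\le20k^2q^k$.
\end{enumerate}
\end{theo}

By (a), the threshold is sharp whenever the edge density is bounded away from zero. This covers, for instance, complete multipartite graphs with any fixed proportions and quasirandom graphs. By (c), the threshold for $K_{n,n}$ is $s=2n/\alpha_k$, which closes the gap in \cite{KN}; for $k=3$ it is about $0.4687n$. By (d), the threshold for $n$-vertex blow-ups of a fixed graph is $q^{k+O(\ln k)}n$. We do not have a closed form for $c_k(G)$ in general, and for graphs with $o(n^2)$ edges we only obtain that the threshold is $o(n)$.

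We assume throughout that $n$ is large, and say that an event holds {\em almost surely} if its probability tends to $1$. A Poisson variable of mean $\mu$ is denoted by $Po(\mu)$.

\section{The general setting}

A {\em graphon} is a symmetric measurable function $W:[0,1]^2\to[0,1]$, and $\|W\|$ is its norm as an operator on $L^2[0,1]$. A graph $G$ on $[n]$ gives the graphon $W_G$ that equals $1$ at $(u,v)$ if $\lceil nu\rceil$ and $\lceil nv\rceil$ are adjacent, and $0$ otherwise. For graphs of growing order we write $G_n\to W$ if all subgraph densities converge to those of $W$. We need the following standard facts \cite[Chapters 10 and 11]{Lov}. Every such sequence of graphs has a convergent subsequence, and every graphon is a limit. If $G_n\to W$, then $\|W_{G_n}\|=\lambda_1(G_n)/n\to\|W\|$, uniformly random induced subgraphs of any growing order converge to $W$ in probability, and the vertices can be labelled so that $W_{G_n}\to W$ in the cut norm.

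\medskip\noindent{\bf Definition}: A {\em trial} consists of an integer $N\ge1$, reals $0<y_1\le\cdots\le y_N$, and a measurable function $h:[0,1]^{N+2}\to\{0,1\}$. A {\em signal} at $u\in[0,1]$ is the random bit $h(u,z_0,\ldots,z_N)$, where each signal has its own independent uniform variables $z_0,\ldots,z_N$. The variable $z_d$ has {\em level} $d$, and all other randomness has level $0$. Write $E_d$ for the conditional expectation given levels $0,\ldots,d$. For a function $X$ of finitely many signals, put
$$X_N=X,\qquad X_{d-1}=-\frac1{y_d}\ln E_{d-1}\,e^{-y_dX_d},\qquad \langle X\rangle=X_0.$$

Given a graphon $W$ and $\alpha>0$, take $D=Po(k\alpha)$ independent uniform points $u_1,\ldots,u_D\in[0,1]$, and join each pair $a,b$ independently with probability $W(u_a,u_b)$. Call this graph the {\em sample}. Give each vertex $a$ its own $k-1$ signals at $u_a$, and call it {\em active} if all of them equal $1$. Let $\tau$ be the size of a smallest vertex cover of the subgraph spanned by the active vertices. Separately, let $\xi$ be the product of $k$ signals at one uniform point. The {\em value} of the trial is
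\begin{equation}\label{value}
E\langle\tau\rangle-(k-1)\alpha\,E\langle\xi\rangle .
\end{equation}
Let $e_k(\alpha,W)$ be the supremum of the values of all trials. It is non-negative, as $h=0$ shows. Finally, with $\sup\emptyset=0$, put
$$c_k(W)=\sup\{c>0:\ e_k(1/c,W)>0\},\qquad c_k(G)=c_k(W_G).$$

The sample stands for the vertices whose lists contain one given colour. The active ones cannot use their other colours, and $\tau$ of them cannot be given this colour either.

The {\em deficiency} $\df(G)$ of a graph with lists is the least number of vertices whose deletion makes it colourable. Theorem \ref{main} follows from the next three results.

\begin{theo}\label{sharp}
Fix $k\ge3$ and $\gamma,\delta>0$, and let $s\ge\gamma n$. Obtain $G^+$ from an $n$-vertex graph $G$ by adding $\lfloor\delta n\rfloor$ copies of independent uniformly random vertices, each with a new random list. Two vertices of $G^+$ are adjacent if their originals are. If $E[\df(G^+)]=o(n)$, then $G$ is almost surely colourable.
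\end{theo}

\begin{theo}\label{location}
Let $k\ge2$. If $G_n\to W$ and $n/s\to\alpha\in(0,\infty)$, then $E[\df(G_n)]/s\to e_k(\alpha,W)$.
\end{theo}

\begin{theo}\label{two}
For $k=2$ and any fixed $\epsilon>0$, if $s\ge2\lambda_1(G)+\epsilon n$, then $G$ is almost surely colourable. Moreover, $c_2(W)=2\|W\|$ for every graphon $W$.
\end{theo}

\noindent{\bf Proof of Theorem \ref{main} and of Theorem \ref{values}(a),(b).}
Part (b) is contained in Theorem \ref{two}. If $n/s\to\alpha<k^{-2}$, the hypergraph formed by the lists is subcritical. All but $o(n)$ lists then almost surely lie in components that are hypertrees, and these have distinct representatives. Hence $c_k(W)\le k^2$ for every $W$, by Theorem \ref{location}.

For the lower bound in (a), take $h=\one\{z_0\le\rho/2\}$. The number of active vertices is Poisson with mean $\mu=k\alpha(\rho/2)^{k-1}$. Splitting them into pairs gives $E[\tau]\ge\rho(\mu-1)/2$. So the value is at least $\frac\rho2(\mu/k-1)$, which is positive when $1/\alpha<(\rho/2)^{k-1}$.

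For Theorem \ref{main} we may pass to a subsequence with $G_n\to W$. We first prove the statement with $c=c_k(W)$ in place of $c_k(G_n)$.

Suppose $s\le(c-\epsilon)n$. Choose $c'>c-\epsilon$ with $e_k(1/c',W)>0$, and induced subgraphs of order $\lfloor s/c'\rfloor\le n$ that converge to $W$. By Theorem \ref{location} their expected deficiency is $\Omega(s)$. Changing one list changes the deficiency by at most $1$, so by Azuma's inequality it is almost surely positive.

Suppose $s\ge(c+\epsilon)n$. For $k=2$ apply Theorem \ref{two}. For $k\ge3$ choose $\delta>0$ with $(1+\delta)c<c+\epsilon$, and pass to a subsequence on which $(1+\delta)n/s\to\alpha$. Then $\alpha c<1$. The subgraph densities of $G^+$ have the same means as those of $G$ up to $o(1)$, and are concentrated by Azuma's inequality, so $G^+\to W$ in probability. If $\alpha>0$, then $E[\df(G^+)]=o(n)$ by Theorem \ref{location}. The same holds if $\alpha=0$, since then only $o(n)$ lists are expected to meet another list. Now apply Theorem \ref{sharp}.

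It remains to show that $c_k(G_n)\to c$. Otherwise $c_k(G_n)\to c'\ne c$ along a subsequence. Take $(c+c')/2$ colours per vertex. By what we proved, applied to $W_{G_n}$, a large enough balanced blow-up $G_n'$ of $G_n$ is colourable with probability within $1/n$ of $\one\{c'<c\}$. But $G_n'\to W$, so this probability tends to $\one\{c<c'\}$, a contradiction. \qed

Section 3 contains the proof of Theorem \ref{sharp}. Section 4 establishes a decorrelation result, which is used in Section 5 to prove Theorem \ref{location}. Theorem \ref{two} is proved in Section 6, and the rest of Theorem \ref{values} in Section 7.

\section{Sharpness of threshold}

We let the copies arrive one at a time, and show that permission to leave $o(n)$ vertices uncoloured postpones failure by only $o(n)$ steps. The telescoping in this argument is due to OpenAI \cite{OA1}; see also \cite{Pan3}, and \cite{OA2} for the deletion of single clauses. The replacement of a short list by several long ones is due to Carenini \cite{Car}. Those arguments rely on the clauses being identically distributed, whereas here all vertices of $G$ may behave differently. We overcome this by using the colours that occur in no list.

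In this section $C$ and $c$ are positive constants that depend only on $k,\gamma,\delta$ and may change from line to line. An {\em item} consists of a {\em type}, which is a vertex of $G$, and a list. Items are adjacent if their types are. Put $n'=\lfloor\delta n\rfloor$ and number the items of $G^+$ by $1,\ldots,n+n'$, starting with $G$. For $0\le t\le n'$, let $F_t$ consist of the first $n+t$ items.

Fix $j\ge0$. A family of items is {\em alive} if its deficiency is at most $j$, and {\em dead} otherwise. A family {\em kills} $F$ if its union with $F$ is dead. The {\em lifetime} of an increasing sequence of families is the number of $t\in\{0,\ldots,n'\}$ at which it is alive. Let $t_j$ be the lifetime of $(F_t)$, and let $t_j^i$ be its lifetime when item $i$ is removed.

Fix $i$, and condition on its type and its list $K$. A {\em long} item has a uniform type and a uniform $k$-subset of $[s]$ as its list. A {\em short} item has a uniform type and a uniform $(k-1)$-subset of $[s]\setminus K$. Let $\psi_d(F)$ be the probability that $d$ independent short items kill $F$. Given distinct $a_1,a_2\in K$, obtain $B_t$ from $F_t$ by removing $i$ and erasing $a_1,a_2$ from all lists.

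\begin{lemma}\label{short}
Let $\Lambda$ be the lifetime of $(B_t)$. For $d\ge1$ and $1\le g\le n'+1$,
$$E\left[\one_{\{\Lambda\ge g\}}\psi_d(B_{\Lambda-g})^2\right]\le Cd^2g^{-4/3}.$$
\end{lemma}

\noindent{\bf Proof.}
Let $F$ be alive, and let $Z_u$ be the set of colours $a$ such that the item $(u,\{a\})$ kills $F$. An item of type $u$ kills $F$ exactly when its list lies in $Z_u$. Let $x$ and $y$ be the probabilities that $F$ is killed by one short item and by one long item, respectively. Treating the types with $|Z_u|<k$ separately and using Jensen's inequality, we get
$$x\le Cy^{(k-1)/k}+Cs^{1-k}.$$

Let $1/(n'+1)\le\theta\le1/(2d)$ and $b=\lceil C'\theta^{-1/(k-1)}\rceil$, where $C'$ is a large constant. We claim that $b$ long items kill $F$ with probability at least $x-\theta$. We may assume $x>\theta$, so that $y\ge cx^{k/(k-1)}$. The probability in question is at least $1-e^{-by}$. If $x\le1/2$, this is at least $1-e^{-2x}\ge x$. If $x>1/2$, it is at least $1-e^{-cb}\ge1-\theta$. This proves the claim.

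Now replace $d$ short items, one at a time, by $b$ long items each, applying the claim conditionally on all the other items. It follows that $db$ long items kill any family $F$ with probability at least $\psi_d(F)-d\theta$.

Consider the first $t$ with $\psi_d(B_t)\ge2d\theta$. Each later batch of $db$ arrivals kills $B_t$ with probability at least $d\theta$, independently, because erasing colours can only help to kill. If $\Lambda\ge g$ and $\psi_d(B_{\Lambda-g})\ge2d\theta$, then $B_t$ survives at least $g-2$ arrivals. Hence
$$Pr[\Lambda\ge g,\ \psi_d(B_{\Lambda-g})\ge2d\theta]\le Ce^{-g\theta/b}\le C\exp(-cg\theta^{k/(k-1)}).$$
The final bound is trivially valid for $\theta<1/(n'+1)$ and for $\theta>1/(2d)$. Integrating it against $8d^2\theta\,d\theta$ gives $Cd^2g^{-2(k-1)/k}\le Cd^2g^{-4/3}$. \qed

\begin{lemma}\label{delay}
For all $i$, $j$ and $g\ge1$, we have $Pr[t_j^i-t_j\ge g]\le Cg^{-4/3}$.
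\end{lemma}

\noindent{\bf Proof.}
We may assume $g\le n'+1$, so events of probability $O(n^{-2})$ can be ignored. In particular, we assume that at most one other list has two or more colours in $K$.

Suppose $t_j^i-t_j\ge g$. Colour all but at most $j$ items of $F_{t_j^i-1}-i$. Since $k\ge3$, there are distinct $a_1,a_2\in K$ such that the items coloured $a_1$ or $a_2$ have just one colour of $K$ in their lists. Let $I_1,I_2$ be these two colour classes, and $I=I_1\cup I_2$. Let $B_t^I$ be $B_t$ without the items of $I$, and let $\Lambda^I$ be its lifetime. Our colouring shows that $\Lambda^I\ge t_j^i$.

Put $t=t_j^i-g\ge t_j$. The items of $I_1$, with $a_1$ erased, kill $B_t^I$. Indeed, otherwise we could give $a_1$ to $i$ and $a_2$ to the independent set $I_2$, and $F_t$ would be alive. The same holds for $I_2$. By monotonicity, both families kill $B^I_{\Lambda^I-g}$. In particular, both are non-empty.

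For a set $J$ of indices, let $\psi_J(F)$ be the probability that $F$ is killed by new items indexed by $J$, whose lists are uniform $(k-1)$-subsets of $[s]\setminus K$. The type of such an item is its index if that is at most $n$, and is uniformly random otherwise. For fixed $I$, the items of $I$ are independent of $(B_t^I)$. So the union bound gives
\begin{equation}\label{union}
Pr[t_j^i-t_j\ge g]\le O(n^{-2})+\sum_{a_1,a_2,I_1,I_2}\Big(\frac ks\Big)^{|I|}E\left[\one_{\{\Lambda^I\ge g\}}(\psi_{I_1}\psi_{I_2})(B^I_{\Lambda^I-g})\right].
\end{equation}

We next remove the dependence of $B^I$ on $I$. By Azuma's inequality there is a constant $\eta>0$ such that, with probability $1-e^{-\Omega(n)}$, at least $2\eta s$ colours outside $K$ occur in no list of $B^I_{n'}$. The weights $(k/s)^{|I|}$ with $|I|=d$ sum to at most $C^d/d!$. Thus the exceptional event and the terms with $|I|>\eta s$ contribute $O(n^{-2})$ to (\ref{union}).

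In the remaining cases, complete $B^I$ to $B$ by drawing the items of $I$ from their original distribution. With conditional probability at least $\eta^{|I|}$, their lists have distinct representatives among the unused colours. When this happens, $\Lambda=\Lambda^I$, and $\psi_{I_1},\psi_{I_2}$ can only increase. So we may replace $B^I,\Lambda^I$ by $B,\Lambda$ in (\ref{union}), at the cost of a factor $\eta^{-|I|}$.

A uniformly random index yields a short item. Therefore
$$\sum_{|J|=d}\psi_J(F)\le\frac{(n+n')^d}{d!}\,\psi_d(F).$$
Up to $O(n^{-2})$, the right side of (\ref{union}) is thus at most
$$\sum_{a_1,a_2}\ \sum_{d_1,d_2\ge1}\frac{C^{d_1+d_2}}{d_1!\,d_2!}\,E\left[\one_{\{\Lambda\ge g\}}\psi_{d_1+d_2}(B_{\Lambda-g})^2\right],$$
and Lemma \ref{short} completes the proof. \qed

\noindent{\bf Proof of Theorem \ref{sharp}.}
If $t_j-t_{j-1}\ge g\ge1$, then $F_{t_j-1}$ has deficiency exactly $j$. Each of the $j$ items $i$ left out by an optimal colouring satisfies $t^i_{j-1}\ge t_j$. By Lemma \ref{delay},
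$$j\,Pr[t_j-t_{j-1}\ge g]\le Cng^{-4/3}.$$
For $1\le j\le n$ this gives $E[t_j-t_{j-1}]\le C(n/j)^{3/4}$, and hence $E[t_j-t_0]\le Cn^{3/4}j^{1/4}$. Choose $j=o(n)$ with $E[\df(G^+)]=o(j)$. By Markov's inequality, almost surely $t_j=n'+1$ and $t_j-t_0\le n'$. Then $t_0\ge1$, that is, $G$ is colourable. \qed

\section{Decorrelation}

The expression (\ref{value}) is of the type proposed by M\'ezard and Parisi \cite{MP}. Such formulas were recently proved for diluted spin glasses by OpenAI \cite{OA3} and Panchenko \cite{Pan1,Pan2}. The main difficulty is to make the signals independent, and we give a self-contained argument for this. Equally spaced exponents, a martingale bound, and induction on the number of leaves of a tree are ideas from \cite{OA3}. We combine them with a perturbation in the spirit of Montanari's pinning lemma \cite{Mon}.

\medskip\noindent{\bf Definition}: A {\em cascade} is a random sequence $\omega=(\omega_1,\ldots,\omega_N)$ together with exponents $0=m_0<m_1\le\cdots\le m_N=1$. Write $E_d$ and $\Var_d$ for expectation and variance given $\omega_1,\ldots,\omega_d$. For a bounded function $X(\omega)$, put
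$$R_NX=X,\qquad R_{d-1}X=\frac1{m_d}\ln E_{d-1}\,e^{m_dR_dX}.$$
To {\em tilt} by $X$ is to multiply the conditional law of each $\omega_d$ by $\exp(m_d(R_dX-R_{d-1}X))$. A superscript $X$ refers to the tilted cascade.
\medskip

The operator $R_d$ is monotone, commutes with adding constants, and is additive over functions of independent cascades. Downward induction on $d$ gives
\begin{equation}\label{cocycle}
R_d(X+Y)=R_dX+R_d^XY,\qquad \frac{\partial}{\partial t}R_d(X+tY)\Big|_{t=0}=E_d^XY.
\end{equation}
In particular, tilting by $X$ and then by $Y$ is the same as tilting by $X+Y$.

An {\em $\ell$-tree} $T$ is a rooted tree with $\ell$ labelled leaves, all at depth $N$. A vertex $v$ has depth $|v|$, parent $v^-$ and $b_v$ children. Let $d(T)$ be the least depth of a vertex with $b_v\ge2$, and $d(T)=N$ if $\ell=1$. To sample the cascade along $T$, draw $\omega_d$ at each vertex of depth $d$ from its conditional law given the values at the ancestors, independently for different vertices. Each leaf $a$ then carries a copy of $\omega$, and $X^{(a)}$ denotes the value of $X$ there.

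Let $d\le d(T)$, and let $X_v$ be the value of $R_{|v|}X$ at $v$. Given the first $d$ levels, tilting by $X$ multiplies the law of the sample along $T$ by the exponential of
\begin{equation}\label{density}
\sum_{|v|>d}m_{|v|}(X_v-X_{v^-})=\sum_{a=1}^\ell X^{(a)}-\sum_{d\le|v|<N}w_vX_v .
\end{equation}
Here $w_v=b_vm_{|v|+1}-m_{|v|}$, with $m_d$ read as $0$. The $w_v$ are non-negative and sum to $\ell$, so (\ref{density}) has absolute value at most $2\ell\sup|X|$.

Define a random $\ell$-tree, with law $\pi_\ell^d$, as follows. Start from a path. To pass from $\ell$ to $\ell+1$ leaves, attach a new branch at $v$ with probability $w_v/\ell$. Then, still reading $m_d$ as $0$,
\begin{equation}\label{product}
\pi_\ell^d(T)=\frac1{(\ell-1)!}\prod_v\prod_{b=1}^{b_v-1}\big(b\,m_{|v|+1}-m_{|v|}\big).
\end{equation}
This is symmetric in the labels, so any $\ell'$ prescribed leaves span, with the root, a tree of law $\pi_{\ell'}^d$. Put $\pi_\ell=\pi_\ell^0$. Note that $\pi_\ell^d(T)=\pi_\ell(T)$ when $d(T)>d$. The following is the usual replica expansion.

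\begin{lemma}\label{expand}
If $\sup|f|<1$, then
$$R_d\ln(1-f)=-\sum_{\ell\ge1}\frac1\ell\sum_T\pi_\ell^d(T)\,E_d\prod_{a=1}^\ell f^{(a)}.$$
\end{lemma}

\noindent{\bf Proof.}
For $0\le t\le1$ tilt by $\ln(1-tf)$, and put $g=f/(1-tf)$. Let $A_\ell(t)$ be the tilted conditional mean of $\prod_ag^{(a)}$, averaged over $\pi_\ell^d$. By (\ref{cocycle}), $\partial_tR_d\ln(1-tf)=-A_1$. Differentiating $\prod_ag^{(a)}$ produces the factor $\sum_ag^{(a)}$. Differentiating the density produces, by (\ref{density}), the factor $-\sum_ag^{(a)}+\sum_vw_v\bar g_v$, where $\bar g_v$ is the tilted mean of $g$ on a new branch at $v$. Thus $A_\ell'=\ell A_{\ell+1}$, and the stated series is a Taylor series in $t$. With $\varrho=\sup|f|$, the remainder after $\ell-1$ terms is at most
$$\int_0^1(1-t)^{\ell-1}\frac{\varrho^\ell}{(1-t\varrho)^\ell}\,dt\le\frac{\varrho^\ell}{1-\varrho},$$
which tends to $0$. \qed

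We now describe the perturbation. Let $\mathcal X$ be a finite set of {\em sites}. Let $\Sigma$ be a finite set of {\em configurations} $\sigma$, each of which assigns a bit $\sigma_x$ to every site, and let $\Phi:\Sigma\to\mathbb R$ be arbitrary. For the rest of this section $N$ is a power of $2$ and $m_d=d/N$.

For a power $Q\le N$ of $2$, the {\em windows} are the intervals $[iN/Q,(i+1)N/Q)$, $0\le i<Q$. Two leaves {\em meet} at the depth of their last common ancestor. The {\em pattern} of a tree records, for each pair of leaves, the index of the window in which they meet. A {\em probe} is a tuple $(\ell,Q,P,J,t)$, where $P$ is a pattern on $\ell$ leaves, $J\subseteq[\ell]$, and $t\in(0,4^{-\ell}]$ is rational. Fix a distribution, not depending on $N$, that gives every probe positive probability.

Before tilting, $\omega$ consists of the following independent ingredients.
\begin{enumerate}
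\item The last level contains a uniform $\sigma\in\Sigma$.
\item Each level $d<N$ contains a {\em switch} $\theta_d$. It is {\em off} with probability $1-N^{-1/2}$. Otherwise it consists of a random probe and an independent uniform site.
\item For each $d$, every later level contains infinitely many uniform signs reserved for $\theta_d$.
\end{enumerate}
Suppose $\theta_d$ consists of $(\ell,Q,P,J,t)$ and $x$. For each pair $a<b$ in $[\ell]$, whose window in $P$ is $[w,w')$, take new reserved signs $z_{ab}$ of level $w$ and $z'_{ab}$ of level $w'$. Put
$$\zeta_a=\prod_{b>a}(z_{ab}+z'_{ab})\prod_{b<a}(z_{ba}-z'_{ba}),\qquad Y_{d,\theta_d}=\ln\Big(1-t\sigma_x\sum_{a\in J}\zeta_a\Big).$$
Set $Y_{d,\theta_d}=0$ instead if the switch is off, if $Q>N$, or if some window of $P$ has $w\le d$. In all cases $|Y_{d,\theta_d}|\le\ln2$. Two leaves share a sign of level $w$ exactly when they meet at depth at least $w$. So, for independent signs sampled along an $\ell$-tree $T$,
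\begin{equation}\label{select}
E\prod_{a=1}^\ell\zeta_a^{(a)}=\one\{T\text{ has pattern }P\}.
\end{equation}

The {\em probed cascade} is obtained by tilting by $\Phi(\sigma)+\sum_dY_{d,\theta_d}$. In the rest of this section $E$, $E_d$ and $R_d$ refer to it. Vectors in $\mathbb R^{\mathcal X}$ are multiplied coordinatewise, and the inner product $(\cdot,\cdot)$ and the norm are those of the uniform probability measure on $\mathcal X$. Define
$$V_T(x)=\prod_{a=1}^\ell\sigma_x^{(a)},\qquad M_T=E_{d(T)}V_T,\qquad \kappa_d(V)=E\sup_{\|\phi\|\le1}\Var_d\,(\phi,V).$$
We regard all the $M_T$ as functions of a single copy of $\omega$.

\begin{theo}\label{decor}
For each $\ell$, uniformly in $\mathcal X,\Sigma,\Phi$,
$$\lim_{N\to\infty}\frac1N\sum_T\pi_\ell(T)\sum_{d\le d(T)}\kappa_d(V_T)=0.$$
\end{theo}

The idea is that $E_dV_T$ is a bounded martingale, so a typical switch hardly affects it. On the other hand, the effect of a switch is essentially a covariance.

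\medskip\noindent{\bf Proof.}
We use induction on $\ell$. All limits below are uniform in $\mathcal X,\Sigma,\Phi$.

\smallskip{\em Step 1: below the first branching.}
For $\ell\ge2$, group the leaves of $T$ by their ancestors at depth $d(T)+1$, and let $T_1,T_2,\ldots$ be the trees that the groups span with the root. By (\ref{product}), $\pi_\ell(T)\le C_\ell N^{-1}\prod_i\pi_{\ell_i}(T_i)$. So, for any $\varphi\ge0$ that ignores the labels,
\begin{equation}\label{dominate}
\sum_T\pi_\ell(T)\sum_i\varphi(T_i,d(T))\le\frac{C_\ell}N\sum_{\ell'<\ell}\sum_{T'}\pi_{\ell'}(T')\sum_{d<d(T')}\varphi(T',d).
\end{equation}
Given the first $d(T)$ levels, $V_T$ is the product of the independent $0$--$1$ vectors $V_{T_i}$. The Efron--Stein inequality gives $\kappa_{d(T)}(V_T)\le\sum_i\kappa_{d(T)}(V_{T_i})$. By (\ref{dominate}) and induction,
\begin{equation}\label{below}
\sum_T\pi_\ell(T)\,\kappa_{d(T)}(V_T)\to0.
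\end{equation}
For $\ell=1$ this sum is zero. Further, let $Z$ be a scalar function of the sample along $T$, and let $d\le d(T)$. Conditioning on the first $d(T)$ levels and using Cauchy--Schwarz, we get
\begin{equation}\label{replace}
E\big\|E_d[(V_T-M_T)Z]\big\|^2\le\sup|Z|^2\,\kappa_{d(T)}(V_T).
\end{equation}

{\em Step 2: rounding.}
Fix $Q$. Let $\hat d$ be $d$ rounded down to a multiple of $N/Q$, and obtain $\hat T$ by rounding all meeting depths of $T$. We claim that
\begin{equation}\label{round}
\sum_T\pi_\ell(T)\,E\|M_T-M_{\hat T}\|^2\le C_\ell/Q.
\end{equation}
This is trivial for $\ell=1$. Otherwise put $d=d(T)$. By (\ref{dominate}), the trees in which some $d(T_i)$ shares a window with $d$ have weight at most $C_\ell/Q$. For the other trees, $M_T=\prod_iE_dM_{T_i}$ and $M_{\hat T}=\prod_iE_{\hat d}M_{\hat T_i}$, so
$$E\|M_T-M_{\hat T}\|^2\le2\ell\sum_i\Big(E\|(E_d-E_{\hat d})M_{T_i}\|^2+E\|M_{T_i}-M_{\hat T_i}\|^2\Big).$$
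Martingale increments are orthogonal, so $\frac1N\sum_dE\|(E_d-E_{\hat d})M_{T'}\|^2\le1/Q$ for every $T'$. Now (\ref{round}) follows from (\ref{dominate}) by induction.

For a pattern $P$, write $T\in P$ if $T$ has this pattern. Put
$$\pi(P)=\sum_{T\in P}\pi_\ell(T),\qquad U_P=\sum_{T\in P}\pi_\ell(T)M_T,\qquad \bar M_P=U_P/\pi(P).$$
The tree $\hat T$ depends only on $P$; put $d(P)=d(\hat T)$. An average minimises the mean square distance, so (\ref{round}) also holds with $\bar M_P$ in place of $M_{\hat T}$.

\smallskip{\em Step 3: a switch has little effect.}
Fix $P$. For arrays $A_d(x,x')$ determined by the first $d$ levels, write $A_d\approx0$ if
$$\frac1N\sum_{0<d<d(P)}E\Big[\one_{\{\theta_d\text{ off}\}}\,|\mathcal X|^{-2}\sum_{x,x'}A_d(x,x')^2\Big]\to0.$$
Given the earlier levels and the rest of $\omega_d$, the law of $\theta_d$ has density between $1/4$ and $4$ relative to its untilted law, because $|Y_{d,\theta_d}|\le\ln2$. In particular, $\theta_d$ is off with probability $1-O(N^{-1/2})$.

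Fix a probe $(\ell,Q,P,J,t)$, of probability $\nu$, and let $Y_x$ be the function it defines at level $d$ and site $x$. By (\ref{cocycle}), changing $\theta_d$ from off to this probe and site tilts the later levels by $Y_x$. Bounding the conditional variance of $E_dV_T$ over $\theta_d$ from below, we get for $T\in P$
$$E\|E_dV_T-E_{d-1}V_T\|^2\ge\frac{\nu}{4\sqrt N}\,E\Big[\one_{\{\theta_d\text{ off}\}}\,|\mathcal X|^{-1}\sum_x\|E_d^{Y_x}V_T-E_dV_T\|^2\Big].$$
The left sides sum to at most $1$ over $d$. Hence $E_d^{Y_x}V_T(x')-E_dV_T(x')\approx0$, uniformly in $T\in P$. By (\ref{density}), the tilt by $Y_x$ has bounded density. So (\ref{below}) and (\ref{replace}) allow us to replace $V_T$ by $M_T$ after summing over $T$ with weights $\pi_\ell(T)$. This gives
\begin{equation}\label{noeffect}
E_d^{Y_x}U_P(x')-E_dU_P(x')\approx0.
\end{equation}

{\em Step 4: the effect is a covariance.}
Let $\theta_d$ be off, and put $Z=U_P(x')\in[0,1]$. By (\ref{cocycle}), $R_d^{uZ}Y_x=R_d(Y_x+uZ)-R_d(uZ)$, and the derivative of this at $u=0$ is the left side of (\ref{noeffect}). Apply Lemma \ref{expand} in the cascade tilted by $uZ$, with $f=t\sigma_x\sum_{a\in J}\zeta_a$, and differentiate. We obtain
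\begin{equation}\label{response}
E_d^{Y_x}Z-E_dZ=-\sum_{j\ge1}\frac1j\sum_T\pi_j^d(T)\,E_d\Big[\Xi_T\prod_{a=1}^jf^{(a)}\Big].
\end{equation}
Here $\Xi_T=\sum_{|v|>d}m_{|v|}(\bar Z_v-\bar Z_{v^-})$, and $\bar Z_v$ is the value of $E_{|v|}Z$ at $v$. As in (\ref{density}), $|\Xi_T|\le2j$. Since $|f|\le1/2$, the same bound justifies differentiating term by term.

Sum (\ref{response}) over $J\subseteq[\ell]$ with the signs $(-1)^{\ell-|J|}$. Only products that contain all of $\zeta_1,\ldots,\zeta_\ell$ remain. So the terms with $j<\ell$ vanish, and those with $j>\ell$ total $O_\ell(t^{\ell+1})$. Since $\theta_d$ is off, its reserved signs are uniform and independent of everything else, and $Z$ does not depend on them. By (\ref{select}) and symmetry in the labels, the terms with $j=\ell$ give $-(\ell-1)!\,t^\ell A_d(x,x')$, where
$$A_d(x,x')=\sum_{T\in P}\pi_\ell(T)\,E_d[\Xi_TV_T(x)].$$
This array does not depend on $t$. Letting first $N\to\infty$ and then $t\to0$, we conclude from (\ref{noeffect}) that $A_d\approx0$.

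Use (\ref{below}) and (\ref{replace}) once more to replace $V_T$ by $M_T$ in $A_d$. The terms of $\Xi_T$ with $|v|>d(T)$ then contribute zero. Writing $\Delta_i=E_i-E_{i-1}$, we are left with
$$K_d(x,x'):=\sum_{i>d}m_i\,E_d\big[\Delta_iU_P(x)\,\Delta_iU_P(x')\big]\approx0.$$
For $\|\phi\|\le1$,
$$m_d\Var_d\,(\phi,U_P)\le\sum_{i>d}m_iE_d(\phi,\Delta_iU_P)^2\le\Big(|\mathcal X|^{-2}\sum_{x,x'}K_d(x,x')^2\Big)^{1/2}.$$
Hence $\frac1N\sum_{d<d(P)}m_d\,\kappa_d(U_P)\to0$. The factor $m_d=d/N$ can be dropped, since $\kappa_d(U_P)\le1$. Also $\pi(P)\kappa_d(\bar M_P)\le\kappa_d(U_P)^{1/2}$, and so
\begin{equation}\label{smeared}
\frac1N\sum_{d<d(P)}\pi(P)\,\kappa_d(\bar M_P)\to0.
\end{equation}

Finally, for $T\in P$ and $d<d(P)$,
$$\kappa_d(V_T)\le3\Big(\kappa_{d(T)}(V_T)+E\|M_T-\bar M_P\|^2+\kappa_d(\bar M_P)\Big).$$
At most $N/Q$ levels satisfy $d(P)\le d\le d(T)$, and the number of patterns is bounded in terms of $\ell$ and $Q$. By (\ref{below}), Step 2 and (\ref{smeared}), the upper limit in the theorem is at most $C_\ell/Q$. Since $Q$ is arbitrary, it is zero. \qed

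Suppose now that $\mathcal X$ is split into $r$ classes of equal size. Let $x_1,\ldots,x_q$ be independent sites, each uniform in a prescribed class. Given the first $d$ levels, run $q$ independent continuations of the probed cascade, ending in $\sigma^1,\ldots,\sigma^q$. Let $R_d^\otimes$ refer to this joint cascade.

\begin{coro}\label{indep}
Fix $r$, a function $X:\{0,1\}^q\to(-\infty,0]$ and $\epsilon>0$. For all small enough $\eta>0$ and then all large enough $N$, every probed cascade satisfies
$$\Big|E\,R_0X(\sigma_{x_1},\ldots,\sigma_{x_q})-E\,R_d^\otimes X(\sigma^1_{x_1},\ldots,\sigma^q_{x_q})\Big|\le\epsilon.$$
The expectations are over the sites, a uniform level $0\le d<\eta N$, and the first $d$ levels.
\end{coro}

\noindent{\bf Proof.}
Expand both terms by Lemma \ref{expand}, with $f=1-e^X$. The series converge uniformly, so it suffices to consider a fixed $\ell$. Under $\pi_\ell$, two leaves meet at a uniform depth. Thus the trees with $d(T)\ge\eta N$, on which $\pi_\ell$ and $\pi_\ell^d$ agree, have weight at least $1-\ell^2\eta$.

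For such a tree, expand $f$ as a multilinear polynomial. The average of $\prod_af^{(a)}$ over the sites becomes a fixed linear combination of products $\prod_{i\le q}\varrho_i$. Each $\varrho_i$ is either $1$ or the average of $V_{T'}$ over a class, where $T'$ is spanned by a prescribed set of leaves. With independent continuations, $E_d\prod_i\varrho_i$ is replaced by $\prod_iE_d\varrho_i$. The difference is at most $\sum_i(\Var_d\varrho_i)^{1/2}$, and $E\Var_d\varrho_i\le r\kappa_d(V_{T'})$. For fixed $\eta$, its average over $T$ and $d$ tends to $0$ by Theorem \ref{decor}. \qed

\section{Location of threshold}

We first solve a model in which all information about the graph is confined to the individual colours, and then show that it approximates every dense graph.

Let $H$ be a fixed graph whose vertices are split into $r$ classes $H_1,\ldots,H_r$ of equal size, and let $I$ be its number of independent sets. In the {\em finite model} $(H,r)$, the sites of class $j$ are the elements of $[s]\times H_j$. A configuration assigns an independent set of $H$ to every colour. We put $\sigma_{(a,v)}=1$ if $v$ is {\em not} in the set assigned to $a$. There are $Po(\alpha s)$ independent {\em clauses}. Each picks a uniform class and $k$ independent uniform sites of this class, and is {\em violated} if all its sites have $\sigma_x=1$. Let $\df_H$ be the least possible number of violated clauses.

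The class of $u\in[0,1]$ is $\lceil ru\rceil$. An {\em $r$-trial} is a trial in which $h$ depends on $u$ only through its class. Its {\em $H$-value} is defined by (\ref{value}), except that every vertex of the sample picks a uniform vertex of $H$ in its class, and adjacency is copied from $H$. Let $e_H$ be the supremum of the $H$-values of the $r$-trials.

\begin{prop}\label{finite}
As $s\to\infty$, we have $E[\df_H]/s\to e_H$.
\end{prop}

\noindent{\bf Proof.}
For the lower bound we use the interpolation method \cite{FL,PT}. Fix an $r$-trial and $\beta\ge y_N$. Form a cascade whose first $N$ levels carry the variables of the signals, with $m_d=y_d/\beta$. Add a last level, with exponent $1$, that carries a uniform configuration. For a function $X$ of the signals, $R_0(-\beta X)=-\beta\langle X\rangle$.

A {\em demand} picks a uniform class, one uniform site of it, and $k-1$ new signals of that class. It is violated if all these $k$ bits equal $1$. Take $Po(t\alpha s)$ clauses and $Po((1-t)k\alpha s)$ demands, let $X$ count the violated ones, and put $\varphi(t)=E\,R_0(-\beta X)$. At $t=0$ the colours are independent, and the least number of violated demands at one colour is a copy of $\tau$. Hence
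$$\varphi(0)\le-\beta s\,E\langle\tau\rangle,\qquad\varphi(1)\ge-\beta E[\df_H]-s\ln I.$$

The derivative in a Poisson mean is the expected effect of adding one more object. By (\ref{cocycle}) and Lemma \ref{expand},
$$\varphi'(t)=-\alpha s\sum_{\ell\ge1}\frac{(1-e^{-\beta})^\ell}\ell\sum_T\pi_\ell(T)\,E\big[\varrho^k-k\varrho\mu^{k-1}\big].$$
Here a class is chosen uniformly, and the tilted cascade is sampled along $T$. Then $\varrho$ is the fraction of sites of this class whose bit is $1$ at all leaves, and $\mu$ is the probability that a new signal of this class is $1$ at all leaves. By convexity, $\varrho^k-k\varrho\mu^{k-1}\ge-(k-1)\mu^k$. Another application of Lemma \ref{expand} gives $\varphi'(t)\le\beta(k-1)\alpha s\,E\langle\xi\rangle$. So $E[\df_H]/s$ is at least the $H$-value of the trial minus $(\ln I)/\beta$. Let $\beta\to\infty$.

For the upper bound we add one colour at a time, following Aizenman, Sims and Starr \cite{ASS}. Fix $\beta$, and let $\Phi$ be $-\beta$ times the number of violated clauses. In the untilted cascade of Section 4, put
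$$\Psi_s=E\,R_0\Big(\Phi+\sum_dY_{d,\theta_d}\Big)\le-\beta E[\df_H]+N\ln2.$$
Here $N$ is a large constant, chosen below. In $\Psi_{s+1}$ we may restrict the switches to sites of the first $s$ colours, with an error of $O_N(1/s)$. Indeed, the law of each switch changes by $O(1/s)$ in total variation, and the quantity averaged at its level varies with the switch by a factor of at most $4$.

The clauses of the larger system that avoid the last colour form a common part of the two systems. Their mean number is $\alpha(s+1)(\frac s{s+1})^k=\alpha s-(k-1)\alpha+O(1/s)$. Up to $O(1/s)$ clauses in expectation, the smaller system has $Po((k-1)\alpha)$ further clauses, and the larger has $Po(k\alpha)$ further clauses with exactly one site in the last colour. Averaging over the independent set of the last colour contributes a factor of at least $e^{-\beta\tau}/I$. Here $\tau$ is computed with the bits of the other sites of these clauses in place of signals. By (\ref{cocycle}),
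\begin{equation}\label{increment}
\Psi_{s+1}-\Psi_s\ge E\,R_0(-\beta\tau)-E\,R_0\Big(-\beta\sum_i\xi_i\Big)-\ln I-o(1).
\end{equation}
Now $R_0$ refers to the probed cascade of the common part, and the $\xi_i$ indicate violation of the $Po((k-1)\alpha)$ further clauses.

Both arguments of $R_0$ in (\ref{increment}) are bounded by $\beta$ times a Poisson count. After truncating these counts, only finitely many functions occur. So by Corollary \ref{indep}, for suitable $\eta$ and $N$ not depending on $s$, we may pass to independent continuations with a total error of at most $1$.

Given the common part, the level $d$ and $\omega_1,\ldots,\omega_d$, the resulting bits are the signals of an $r$-trial. The variable $z_0$ selects a site of the given class, the variables $z_1,\ldots,z_{N-d}$ generate the continuation, and $y_i=\beta m_{d+i}$. The $\xi_i$ are now independent, so their contributions add. Therefore $\Psi_{s+1}-\Psi_s\ge-\beta e_H-\ln I-1-o(1)$. Summing over $s$ gives
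$$\limsup E[\df_H]/s\le e_H+(1+\ln I)/\beta,$$
and we let $\beta\to\infty$. \qed

\noindent{\bf Proof of Theorem \ref{location}.}
Fix $\epsilon>0$. Choose $D_0\ge1$ so that $E[D\one_{\{D>D_0\}}]\le\epsilon$ for every Poisson variable $D$ of mean at most $k^2\alpha$. Let $W_r$ be the average of $W$ over pairs of classes, where $r$ is any power of $2$ large enough that $\|W-W_r\|_1\le\epsilon8^{-D_0}$.

Choose $H$ so that independent uniform vertices from any $D\le D_0$ prescribed classes span a graph within total variation $\epsilon/D_0$ of having independent edges with the probabilities $W_r$. A large random graph with these edge probabilities has this property almost surely. The samples from $W$ and from $H$, with their classes, can then be coupled so that the value and the $H$-value of any $r$-trial differ by at most $3\epsilon$, since $0\le\langle\tau\rangle\le D$. For fixed $y_1,\ldots,y_N$, the value is continuous under convergence of $h$ in measure. So the supremum of the values of the $r$-trials tends to $e_k(\alpha,W)$, and we may assume that
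\begin{equation}\label{close}
|e_H-e_k(\alpha,W)|\le4\epsilon.
\end{equation}

Label $G_n$ so that $W_{G_n}\to W$ in the cut norm, and give the vertex $v$ the class of $v/n$. Generate the instance by drawing lists $L_1,\ldots,L_n$ and assigning them to a uniform ordering $v_1,\ldots,v_n$ of the vertices. Condition on the lists, and put $A_i=\{l<i:L_l\cap L_i\ne\emptyset\}$. The deficiency depends only on the adjacencies between $v_i$ and $v_l$ for $l\in A_i$. We couple these with independent edges that have the probabilities $W_r$.

Reveal the classes of all the $v_i$, and then the vertices themselves in order. Suppose that $|A_i|=D\le D_0$ and $i\le n-\sqrt n$, and fix $b\in\{0,1\}^D$. For a graphon $U$, put
$$f_U(j,u_1,\ldots,u_D)=r\int_{(j-1)/r}^{j/r}\prod_{l=1}^DU(u,u_l)^{b_l}\big(1-U(u,u_l)\big)^{1-b_l}\,du.$$
The conditional probability that $v_i$ has adjacency vector $b$ to $(v_l)_{l\in A_i}$ is the frequency of $b$ among the unused vertices of its class. Given the classes and $(v_l)_{l\in A_i}$, these vertices form a uniform subset of the rest of the class, whose size tends to infinity in probability. So the frequency equals $f_{W_{G_n}}+o(1)$ in probability. Moreover, the class of $v_i$ and the vertices $v_l$, $l\in A_i$, are within $o(1)$ in total variation of being independent and uniform.

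We have $\|f_{W_{G_n}}-f_W\|_2\to0$. To see this, expand the square. Each term is the integral of a product over the edges of $K_{2,D}$, and replacing $W_{G_n}$ by $W$ on one edge changes it by $O_r(\|W_{G_n}-W\|_\Box)$. Also $\|f_W-f_{W_r}\|_1\le D\|W-W_r\|_1$. Summing over $b$, the conditional law of the adjacency vector is at expected total variation distance at most $\epsilon+o(1)$ from the desired product law.

Couple the two optimally at every step. The product law depends only on the classes, so the coupled edges are independent given the classes. The expected number of indices at which the coupling fails, or $|A_i|>D_0$, is at most $(2\epsilon+o(1))n$. Deleting these indices makes the two instances identical.

It remains to compare the instance with independent edges with the finite model. Discard the $O(1)$ expected lists or clauses that repeat a colour or share two colours with another one. Adding or deleting $o(n)$ more, in expectation, makes the lists and their classes agree in the two models. In both models the deficiency is the same function of the conflict graphs of the colours, where the graph of a colour is formed on the lists that contain it. In both, these graphs are independent given the lists and the classes. For a colour in at most $D_0$ lists, they can be coupled to agree with probability at least $1-\epsilon/D_0$. The colours in more than $D_0$ lists and those at which this coupling fails lie in at most $(2\epsilon+o(1))s$ lists in expectation. Altogether,
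$$\big|E[\df(G_n)]-E[\df_H]\big|\le(2\epsilon+o(1))(n+s).$$
As $\epsilon$ is arbitrary, (\ref{close}) and Proposition \ref{finite} complete the proof. \qed

\section{Case $k=2$}

The obstructions below are a version of the bicycles of Chv\'atal and Reed \cite{CR}; see also \cite{KN,Cas}.

\medskip\noindent{\bf Definition}: A {\em chain} is a path $v_1,\ldots,v_t$ in $G$, together with colours $a_0,\ldots,a_t$ such that $L(v_i)=\{a_{i-1},a_i\}$ for all $i$.

\medskip\noindent{\bf Proof of Theorem \ref{two}.}
Let $U$ be a minimal non-colourable set of vertices. For every $v\in U$, each colour of $L(v)$ is in the list of a neighbour in $U$. So in a longest chain in $U$, each of $a_0$ and $a_t$ equals another term of the colour sequence. Either this chain has at most $t-1$ colours, or $a_0=a_t$ is the only coincidence.

In the second case the chain has distinct representatives. By minimality, another vertex of $U$ then has one of its colours. Take a longest chain in $U$ that avoids the vertices of the first chain and starts with one of its colours. The last colour of the new chain has occurred before in the two chains. In both cases we obtain $j\in\{1,2\}$ vertex-disjoint chains with $t$ vertices in all and at most $t-1$ colours.

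Put $\lambda=\lambda_1(G)$. There are at most $n\lambda^{t-1}$ walks with $t$ vertices, so the paths can be chosen in at most $tn^j\lambda^{t-j}$ ways. The $t+j$ terms of the colour sequences can be chosen in at most $(t+2)^6s^{t-1}$ ways. The expected number of such configurations is therefore at most
$$\frac1s\sum_{j=1}^2\sum_{t\ge j}(t+2)^7\Big(\frac{2n}{s-1}\Big)^j\Big(\frac{2\lambda}{s-1}\Big)^{t-j}.$$
This is $O(1/s)$ when $s\ge2\lambda+\epsilon n$, which proves the first statement. With Theorem \ref{location}, it gives $c_2(W)\le2\|W\|$.

Now let $2\alpha\|W\|>1$. Choose a bounded $\phi\ge0$ with $2\alpha(\phi,W\phi)>\|\phi\|_2^2$, and take $h=\one\{z_0\le t\phi(u)\}$. Then $E\langle\xi\rangle=t^2\|\phi\|_2^2$ for small $t$. The event that there are exactly two active vertices and that they are adjacent gives $E\langle\tau\rangle\ge2\alpha^2t^2(\phi,W\phi)-O(t^3)$. So the value is positive for small $t>0$, and $c_2(W)\ge2\|W\|$. \qed

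\section{Case $k\ge3$}

For the complete bipartite graph we need the following result \cite[Theorem 1.1]{Pan3}; see also \cite[Theorem 1.1]{AV}.

\begin{theo}[Panchenko]\label{sat}
Let $k\ge3$. Take $Po(\alpha s)$ clauses, each made of $k$ independent uniform literals on $s$ variables, and let $s\to\infty$. If $\alpha<\alpha_k$, the formula is almost surely satisfiable. If $\alpha>\alpha_k$, there is an $\epsilon>0$ such that almost surely every assignment violates at least $\epsilon s$ clauses.
\end{theo}

\noindent{\bf Proof of Theorem \ref{values}(c).}
The finite model $(K_2,2)$ is the problem for the balanced complete bipartite graph, up to $o(s)$ lists. The finite model $(K_2,1)$ is the formula of Theorem \ref{sat}, since assigning the empty set to a colour never helps. By Theorem \ref{location} and Proposition \ref{finite}, it suffices to show that the two models have the same $e_H$.

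A $2$-trial is a pair $(h_1,h_2)$ of $1$-trials with common $y_1,\ldots,y_N$. The pair $(h,h)$ has the same value in the first model as $h$ has in the second. So it is enough to show that the value of $(h_1,h_2)$ is at most the average of the values of $(h_1,h_1)$ and $(h_2,h_2)$. The term $E\langle\xi\rangle$ is exactly the average of the corresponding terms.

Further, $\tau=\min(A_1,A_2)$, where $A_1,A_2$ are the independent numbers of active vertices in the two classes. With $\beta=y_N$,
$$1-e^{-\beta\tau}=\sum_{t\ge1}\big(e^{-\beta(t-1)}-e^{-\beta t}\big)\one_{\{A_1\ge t\}}\one_{\{A_2\ge t\}}.$$
Apply Lemma \ref{expand}, with $m_d=y_d/\beta$, conditionally on level $0$, and then average. This writes $E\langle\tau\rangle$ as a sum, with non-negative coefficients that do not depend on $h_1,h_2$, of terms $g(h_1)g(h_2)$. Here $g(h_j)$ is the probability that $A_j^{(a)}\ge t_a$ at every leaf $a$ of a given tree, for given $t_a$. The inequality $g(h_1)g(h_2)\le\frac12(g(h_1)^2+g(h_2)^2)$ completes the proof. \qed

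\noindent{\bf Proof of Theorem \ref{values}(d).}
We apply Theorem \ref{main} to balanced blow-ups of $G$ with $m\to\infty$ vertices. A colouring amounts to assigning an independent set of $G$ to each colour so that no list of a copy of $u$ lies in $Z_u$, the set of colours whose independent set omits $u$. By the definition of $\chi_f$, some $Z_u$ has at least $qs$ elements. So, for $s=\Theta(m)$, the probability of colourability is at most
$$2^{ns}\exp\big(-(1+o(1))q^km/n\big).$$
This is $o(1)$ for $s=\lfloor q^km/n^2\rfloor$, which gives the lower bound.

For the upper bound, take $s=\lceil20k^2q^km\rceil$ and an assignment with $|Z_u|\le qs+O(1)$ for all $u$. Call the list of a copy of $u$ {\em stuck} if it lies in $Z_u$. At each step, take a stuck list that has not been treated yet, and enlarge every $Z_u$ by exactly $k$ colours so that it contains this list. Reveal a list only when it gets stuck. The conditional probability that an unrevealed list gets stuck at the next step depends only on the sizes of the sets. So we can couple the process with one in which the added colours are fixed in advance.

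Since $q\ge1/2$, the number of lists stuck within $s/k^2$ steps is thus dominated by a binomial variable of mean
$$m\big(q+1/k+o(1)\big)^k\le e^2q^km<\frac s{2k^2}.$$
Almost surely the process therefore stops with at most $s/k^2$ stuck lists. Every other vertex can take a colour outside its final $Z_u$, and this colour lies in no stuck list.

Finally, $m/s\le2^k$ and $k\ge4$. So the probability that some $i\le s/k^2$ lists have fewer than $i$ colours in their union is at most
$$\sum_{i\le s/k^2}\binom mi\binom s{i-1}\Big(\frac is\Big)^{ki}\le\sum_{i\le s/k^2}\Big(e^22^k\Big(\frac is\Big)^{k-2}\Big)^i=o(1).$$
By Hall's theorem, the stuck lists almost surely have distinct representatives, and these complete the colouring. \qed

\begin{thebibliography}{99}

\bibitem{AV} D. Achlioptas and F. Vorobyev, The random $k$-SAT threshold, arXiv:2612.21251.

\bibitem{ASS} M. Aizenman, R. Sims and S. L. Starr, Extended variational principle for the Sherrington--Kirkpatrick spin-glass model, Phys. Rev. B 68 (2003), 214403.

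\bibitem{Car} G. Carenini, Electronic Colloquium on Computational Complexity, Report 229 (2026).

\bibitem{Cas} C. J. Casselgren, Vertex coloring complete multipartite graphs from random lists of size 2, Discrete Math. 311 (2011), 1150--1157.

\bibitem{CR} V. Chv\'atal and B. Reed, Mick gets some (the odds are on his side), Proc. 33rd FOCS (1992), 620--627.

\bibitem{DSS} J. Ding, A. Sly and N. Sun, Proof of the satisfiability conjecture for large $k$, Ann. of Math. 196 (2022), 1--388.

\bibitem{ERT} P. Erd\H{o}s, A. L. Rubin and H. Taylor, Choosability in graphs, Congr. Numer. 26 (1980), 125--157.

\bibitem{FP} N. Fountoulakis and K. Panagiotou, Sharp load thresholds for cuckoo hashing, Random Structures Algorithms 41 (2012), 306--333.

\bibitem{FL} S. Franz and M. Leone, Replica bounds for optimization problems and diluted spin systems, J. Stat. Phys. 111 (2003), 535--564.

\bibitem{FM} A. Frieze and P. Melsted, Maximum matchings in random bipartite graphs and the space utilization of cuckoo hash tables, Random Structures Algorithms 41 (2012), 334--364.

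\bibitem{HK} D. Hefetz and M. Krivelevich, Colouring graphs from random lists, preprint, 2024.

\bibitem{KN} M. Krivelevich and A. Nachmias, Colouring complete bipartite graphs from random lists, arXiv:math/0512010.

\bibitem{LM} J. Larsson Danielsson and K. Markstr\"om, Polarised random $k$-SAT, Combin. Probab. Comput. 32 (2023).

\bibitem{Lov} L. Lov\'asz, Large Networks and Graph Limits, Amer. Math. Soc., 2012.

\bibitem{MP} M. M\'ezard and G. Parisi, The Bethe lattice spin glass revisited, Eur. Phys. J. B 20 (2001), 217--233.

\bibitem{Mon} A. Montanari, Estimating random variables from random sparse observations, Eur. Trans. Telecommun. 19 (2008), 385--403.

\bibitem{OA1} OpenAI, Computing the random 3-SAT threshold, preprint, github.com/openai/math, 2026.

\bibitem{OA2} OpenAI, Variance of the random $k$-SAT hitting time, preprint, github.com/openai/math, 2026.

\bibitem{OA3} OpenAI, The M\'ezard--Parisi formula for diluted spin glasses, preprint, github.com/openai/math, 2026.

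\bibitem{Pan1} D. Panchenko, The M\'ezard--Parisi formula, arXiv:2610.39545.

\bibitem{Pan2} D. Panchenko, The M\'ezard--Parisi formula for diluted Potts models, arXiv:2611.20345.

\bibitem{Pan3} D. Panchenko, The satisfiability threshold for random $K$-SAT and the zero-temperature M\'ezard--Parisi formula, arXiv:2611.35973.

\bibitem{PT} D. Panchenko and M. Talagrand, Bounds for diluted mean-fields spin glass models, Probab. Theory Related Fields 130 (2004), 319--336.

\bibitem{Viz} V. G. Vizing, Coloring the vertices of a graph in prescribed colors (in Russian), Diskret. Analiz 29 (1976), 3--10.

\end{thebibliography}
\end{document}
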